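\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title{The symplectic classification of convex domains is not Borel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that in every dimension $2n\geq 6$ the relations of symplectomorphism and of symplectic embeddability, on open convex domains with smooth strictly convex boundary, are complete analytic and therefore not Borel. Thus no countable collection of Borel invariants, compared by any Borel rule, can decide either relation. The result already holds for pairs that are arbitrarily $C^\infty$-close to the ball and are not separated by the fine symplectic Banach--Mazur distance, and for embeddings the source may be a single fixed domain. Our domains come from iterated twists in $\CP^{n-1}$ and encode infinite systems of linear equations over the integers. A solution of the system yields a symplectomorphism, and we use pseudoholomorphic lines to recover a solution from an arbitrary embedding.
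\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The best understood symplectic embedding problems have answers of a common shape: one attaches a list of numbers to each domain and compares the lists. For instance, one four-dimensional open ellipsoid embeds into another exactly when their ECH capacities are termwise ordered \cite{M11}, and the same is true for embeddings of concave into convex toric domains \cite{CG}. Much of quantitative symplectic geometry is a search for invariants that would do this job for larger classes of domains. Cieliebak, Hofer, Latschev and Schlenk \cite[Section 3.6]{CHLS} ask how much can be detected by all capacities together. Usher \cite[Section 1.1]{U} asks whether two star-shaped domains must be symplectomorphic if the symplectic Banach--Mazur distances proposed by Ostrover and Polterovich do not separate them.

Each of these questions tests one family of invariants. This paper concerns the question behind them, namely whether \emph{any} explicit criterion can decide symplectomorphism or embeddability. We will see that from dimension six onward none can, even for small smooth perturbations of the ball.

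To state this we need some terminology. All domains are open subsets of $\C^n$ with the standard symplectic form $\omega_0$. We write $U\hookrightarrow V$ if $U$ embeds symplectically into $V$, and $U\cong V$ if they are symplectomorphic. As in \cite{U} we put $aU=\{\sqrt a\,z\mid z\in U\}$, and for star-shaped $U,V$ we let $\delta_f(U,V)$ be the infimum of those $a\geq1$ for which some symplectic embedding $h\co a^{-1/2}U\to V$ has image containing $a^{-1}V$. The \emph{fine symplectic Banach--Mazur distance} is $d_f(U,V)=\max\{\delta_f(U,V),\delta_f(V,U)\}$. It is multiplicative, so its least value is $1$.

\begin{dfn}
Let $\mathcal C_{2n}$ be the set of bounded convex open neighborhoods of the origin in $\C^n$ whose boundary is smooth and has positive definite second fundamental form. We give it the $C^\infty$ topology on radial functions, which makes it a Polish space.
\end{dfn}

The usual mathematical model of an explicit criterion is a Borel set, since the Borel sets are what one obtains from open conditions by countably many logical operations. A subset of a Polish space is \emph{analytic} if it is a projection of a Borel set. It is \emph{complete analytic} if in addition every analytic subset of the Cantor set is its preimage under a continuous map. Complete analytic sets are not Borel. Here is our first main result.

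\begin{theorem}\label{main}
Let $2n\geq6$. Then
\[
\{(U,V)\mid U\cong V\}\qquad\text{and}\qquad\{(U,V)\mid U\hookrightarrow V\}
\]
are complete analytic subsets of $\mathcal C_{2n}\times\mathcal C_{2n}$. Moreover there is $W\in\mathcal C_{2n}$ such that $\{V\mid W\hookrightarrow V\}$ is a complete analytic subset of $\mathcal C_{2n}$.
\end{theorem}

This follows from a more precise statement. Write $\N=\{0,1,\ldots\}$. A \emph{tree} is a nonempty set of finite sequences in $\N$ that is closed under taking initial segments. The trees form a compact space $\Tr$ in the product topology. A tree is \emph{ill-founded} if it contains all initial segments of some infinite sequence, which is then called a \emph{branch}. The ill-founded trees form a complete analytic subset of $\Tr$ \cite[Theorem 27.1]{Ke}.

\begin{theorem}\label{family}
Let $2n\geq6$, and let $\mathcal U\subset\mathcal C_{2n}$ be any neighborhood of the unit ball. There are $W\in\mathcal U$ and continuous maps $T\mapsto U_T$ and $T\mapsto V_T$ from $\Tr$ to $\mathcal U$ with the following properties.
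\begin{itemize}
\item[(a)] For every $T$ we have $W\subset U_T$ and $d_f(U_T,V_T)=1$, and $V_T$ is a $C^\infty$ limit of images of $U_T$ under symplectomorphisms of $\C^n$.
\item[(b)] If $T$ is ill-founded then $U_T\cong V_T$.
\item[(c)] If $T$ is not ill-founded then $W$ does not embed symplectically into $V_T$.
\end{itemize}
\end{theorem}

\begin{cor}\label{criteria}
Let $2n\geq6$, and let $\mathcal R\subset\mathcal C_{2n}\times\mathcal C_{2n}$ be a Borel set containing all symplectomorphic pairs. Then $\mathcal R$ contains a pair $(U,V)$ such that $d_f(U,V)=1$ but $U$ does not embed symplectically into $V$.
\end{cor}

Taking $\mathcal R$ to be everything shows in particular that the answer to Usher's question is negative in these dimensions. The corollary says that the defect cannot be repaired: whatever countable supply of further Borel invariants one adds to the distance, and whatever Borel rule one uses to compare them, some non-embeddable pair will pass every test.

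\subsection{Exhaustions and ordinals}

One can also phrase the phenomenon without reference to Borel sets. Fix $W$ and a sequence $a_k\nearrow1$, and let $E_k^0(V)$ be the set of isotopy classes of symplectic embeddings of $\overline{a_kW}$ into $V$. A natural way to look for an embedding of $W$ is to discard, over and over, the classes that do not extend. So let $E_k^{\alpha+1}(V)$ consist of the restrictions of the classes in $E_{k+1}^\alpha(V)$, and at limit ordinals take intersections. If $W\hookrightarrow V$ then these sets never become empty. Conversely a compatible sequence of classes yields an embedding of $W$, by an argument of McDuff \cite{M91} and Pelayo--V\~u Ng\d{o}c \cite{PV}. It turns out that there is no countable bound on how long the procedure has to run.

\begin{cor}\label{ordinals}
Let $2n\geq6$. There are $W\in\mathcal C_{2n}$ and $a_k\nearrow1$ such that, for every countable ordinal $\alpha$, some $V\in\mathcal C_{2n}$ has $E_0^\alpha(V)\neq\varnothing$ although $W$ does not embed symplectically into $V$.
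\end{cor}

\subsection{Comparison with earlier work}

The large-scale geometry of the symplectic Banach--Mazur distances has been studied in \cite{U}, \cite{SZ} and \cite{CGH}; our results concern what happens inside a single point of the associated metric space. Eliashberg and Hofer \cite{EH} found convex domains whose interiors are symplectomorphic and whose closures are not. Here it is the interiors themselves that are at issue. Kerman and Liang \cite{KL} found non-symplectomorphic domains with equal volumes and Gutt--Hutchings capacities, which they distinguished by other capacities. Our construction relies on knotted embeddings between convex domains, a phenomenon studied in \cite{GU}.

Theorem \ref{main} is modeled on the theorem of Foreman, Rudolph and Weiss \cite{FRW} that isomorphism of ergodic transformations is complete analytic. Hjorth and Kechris \cite{HK} studied the descriptive complexity of biholomorphism, and Seidel \cite{Se} proved that recognizing standard $\C^n$ among Liouville manifolds is algorithmically undecidable in high dimensions. In our setting all of the manifolds are diffeomorphic to the ball and all have symplectomorphic completions.

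Our arguments do not reach dimension four, and we do not know whether any of the above statements hold there. We also do not address the question from \cite{U} of whether $\log d_f$ is complete.

\subsection{Sketch of the proofs}

Our domains have the form $\{|z|^2<r([z])\}$ for functions $r$ on $P=\CP^{n-1}$. This is in the spirit of the tube construction of \cite{U} and \cite{FZ}, which also builds domains from Hamiltonians in one complex dimension less. The function $r$ has two peaks, one at a point and one along a hyperplane. They are joined by a ridge consisting of a nested sequence of ever thinner plateaus. The $k$th plateau is a neighborhood of an arc $\gamma$ between the peaks, with finitely many circles attached.

In the simplest case there is one circle $c_k$ at each stage, and $c_{k+1}$ runs twice around $c_k$. We find Hamiltonian diffeomorphisms $\psi_k$ that preserve the plateaus up to the $k$th and act on that one as a Dehn twist, sending $\gamma$ to $\gamma+c_k$. Given $\xi_k\in\{0,1\}$, we apply $\psi_0^{\xi_0}\cdots\psi_k^{\xi_k}$ to $r$ and pass to the limit, following the approximation by conjugation method of Anosov and Katok \cite{AK}. The resulting domain is at distance $1$ from the original one.

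To make the approximating maps converge on the interior, one must correct the $k$th of them by some power $\psi_k^{b_k}$, where $b_k=2b_{k+1}+\xi_k$. Conversely, the pseudoholomorphic lines in Gromov's proof of non-squeezing \cite{Gr} transport $\gamma$, under any embedding, to compatible homology classes of paths in the plateaus of the target. These classes solve the same equations. Finally, when the circles are allowed to branch, solvability of the equations is as complicated as ill-foundedness of trees. This algebraic fact is a variant of Solecki's construction \cite{So} of group trees of arbitrary height over $\Z$.

\subsection{Organization of the paper}
Section \ref{circular} explains how Hamiltonian diffeomorphisms of $P$ give rise to symplectomorphisms of domains. Section \ref{lines} proves the obstruction. Section \ref{towers} encodes trees by systems of equations, and Section \ref{twists} realizes these systems by twists. Section \ref{ridges} defines the domains and proves the results stated above.

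\section{Circular domains}\label{circular}

From now on $n\geq3$, and $P=\CP^{n-1}$ carries the symplectic form obtained by reduction from the unit sphere. For a smooth function $r\co P\to(\frac14,\infty)$ put
\[
X_r=\{0\}\cup\{z\in\C^n\setminus\{0\}\mid |z|^2<r([z])\}.
\]
Then $aX_r=X_{ar}$. If $r$ is $C^2$-close to $1$ then $X_r\in\mathcal C_{2n}$.

Every smooth path $\Theta_t$ in $\Ham(P)$ is generated by a Hamiltonian $H_t$. Multiply $|z|^2H_t([z])$ by a function of $|z|$ that vanishes near $0$ and equals $1$ for $|z|^2\geq\frac14$. The flow of the product preserves $|z|$, and it covers the flow of $H_t$ where $|z|^2\geq\frac14$. Thus elements of $\Ham(P)$, and smooth paths of them, lift to symplectomorphisms $\hat\Theta$ of $\C^n$, and to smooth paths of these, such that
\begin{equation}\label{lift}
\hat\Theta(X_r)=X_{r\circ\Theta^{-1}}\qquad\text{for all }r>\tfrac14 .
\end{equation}

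\begin{prop}\label{flex}
Let $r,r'\geq1$ be smooth functions on $P$.
\begin{itemize}
\item[(i)] If $r'\circ\Theta_k\to r$ uniformly for a sequence $\Theta_k\in\Ham(P)$, then $d_f(X_r,X_{r'})=1$.
\item[(ii)] If $r'\circ\Theta_t\to r$ uniformly as $t\to\infty$ for a smooth path $\Theta_t\in\Ham(P)$, then $X_r\cong X_{r'}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $1<a<2$. For large $k$ we have $a^{-1}r'\leq a^{-1/2}r\circ\Theta_k^{-1}\leq r'$, so (\ref{lift}) shows that $\delta_f(X_r,X_{r'})\leq a$. The roles of $r$ and $r'$ can be reversed, which proves (i).

For (ii) we adapt the argument of \cite{M91} and \cite{PV}. By (\ref{lift}), for each compact $K\subset X_r$ there is a compact $L\subset X_{r'}$ that contains $\hat\Theta_t(K)$ for all large $t$. Likewise each compact $L\subset X_{r'}$ is contained in $\hat\Theta_t(K)$ for some compact $K\subset X_r$ and all large $t$. So we can inductively choose compact exhaustions $K_k$ of $X_r$ and $L_k$ of $X_{r'}$, and increasing times $t_k$, such that
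\[
L_{k-1}\subset\hat\Theta_t(K_k)\subset L_k^\circ\qquad\text{for }t\geq t_k .
\]
Cutting off the Hamiltonian of $\hat\Theta_t$ for $t\in[t_k,t_{k+1}]$ gives a symplectomorphism $\sigma_k$ supported in $L_k$ with $\sigma_k\hat\Theta_{t_k}=\hat\Theta_{t_{k+1}}$ on $K_k$. The maps $\phi_k=\sigma_1^{-1}\cdots\sigma_{k-1}^{-1}\hat\Theta_{t_k}$ send $K_k$ into $X_{r'}$ and satisfy $\phi_{k+1}=\phi_k$ on $K_k$. They therefore define a symplectic embedding $X_r\to X_{r'}$. It is onto, because $\sigma_1,\ldots,\sigma_{k-1}$ preserve $L_{k-1}$ and hence $\phi_k(K_k)\supset L_{k-1}$.
\end{proof}

\section{Lines}\label{lines}

In this section we extract topological information from an arbitrary symplectic embedding $X_r\to X_{r'}$. For $\ell,\ell'\in P$ let $d(\ell,\ell')$ be the sine of the angle between the two complex lines, and define continuous functions
\[
r_-(\ell)=\min_{\ell'}\big(1+d(\ell,\ell')^2\big)r(\ell'),\qquad
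r_+(\ell)=\max_{\ell'}\big(1-d(\ell,\ell')^2\big)r(\ell').
\]

\subsection{An area estimate}
Fix $\ell\in P$. Let $\mu_1(z)$ and $\mu_2(z)$ be the squared norms of the orthogonal projections of $z$ to $\ell$ and $\ell^\perp$. For a nonempty closed set $K\subset\C^n$ put
\[
\varphi_{K,\ell}(z)=\sup_{v\in K}\ \sum_{j=1}^2\mu_j(v)\left(1+\log\frac{\mu_j(z)}{\mu_j(v)}\right),
\]
where a summand with $\mu_j(v)=0$ is read as zero.

\begin{lemma}\label{psh}
The function $\varphi_{K,\ell}$ is plurisubharmonic and equals $|z|^2$ on $K$. If $C,s>0$ and $\mu_j(z)\leq Cs^{m_j}$ for $j=1,2$, then
\begin{equation}\label{growth}
\varphi_{K,\ell}(z)\leq 2C+\sup_{v\in K}\Big(\big(m_1\mu_1(v)+m_2\mu_2(v)\big)\log s\Big).
\end{equation}
\end{lemma}

\begin{proof}
For each $v$ the sum is plurisubharmonic in $z$. It is upper semicontinuous in $(v,z)$, and tends to $-\infty$ as $|v|\to\infty$, locally uniformly in $z$. Hence the supremum is upper semicontinuous, and so plurisubharmonic. The other claims follow from the inequality $\mu(1+\log(t/\mu))\leq t$, which is an equality for $\mu=t$.
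\end{proof}

Now suppose that $1\leq r,r'\leq\frac32$ and that $\phi\co X_r\to X_{r'}$ is a symplectic embedding. Write $\CP^n=\C^n\cup P$, and choose a K\"ahler form on $\CP^n$ that equals $\omega_0$ on $\{|z|^2\leq2\}$. For $\frac34<a<1$ let $\mathcal J_a$ be the space of tame almost complex structures on $\CP^n$ that equal $\phi_*i$ near $\phi(\overline{aX_r})$ and are standard outside a compact subset of $X_{r'}$. These spaces are nonempty and connected, and they decrease as $a$ increases.

By a \emph{$J$-line}, for $J\in\mathcal J_a$, we mean a $J$-holomorphic map $u\co\C\cup\{\infty\}\to\CP^n$ of degree one with $u(0)=\phi(0)$ and $u(\infty)\in P$. By positivity of intersections $u$ meets $P$ only at $\infty$, and does so transversely. Thus $u(w)=w\,\tilde y(u)+O(1)$ as $w\to\infty$, where $\tilde y(u)\in\C^n\setminus\{0\}$. Put $\tilde x(u)=(\phi^{-1}\circ u)'(0)$.

\begin{lemma}\label{area}
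If $J\in\mathcal J_a$ and $u$ is a $J$-line, then $\tilde x(u)\neq0$, and the points $x=[\tilde x(u)]$ and $y=[\tilde y(u)]$ of $P$ obey
\begin{equation}\label{ineq}
a\,r_-(x)\leq r'_+(y).
\end{equation}
\end{lemma}

\begin{proof}
Normalize $d^c$, taken with respect to the standard complex structure, so that $dd^c|z|^2=\omega_0/\pi$ and $dd^c\log|w|^2$ is the unit point mass on $\C$. Let $A$ be the integral of $u^*\omega_0/\pi$ over $u^{-1}(X_{r'})$.

Take $\varphi=\varphi_{K,y}$ with $K=\overline{X_{r'}}$. The current $d(u^*d^c\varphi)$ on $\C$ equals $u^*\omega_0/\pi\geq0$ over $X_{r'}$. Over the open set where $J$ is standard it equals $dd^c(\varphi\circ u)\geq0$. These two open sets cover $\C^n$. As $w\to\infty$ we have $\mu_1(u)=O(|w|^2)$ and $\mu_2(u)=O(1)$, so (\ref{growth}) gives $\varphi\circ u\leq r'_+(y)\log|w|^2+O(1)$. By Stokes' theorem the total mass of the current is at most $r'_+(y)$. Hence $A\leq r'_+(y)\leq\frac32$.

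Next choose $a'\in(a,1)$ such that $J=\phi_*i$ on $\phi(a'X_r)$. Then $f=\phi^{-1}\circ u$ is a proper holomorphic map from $\Sigma=u^{-1}(\phi(a'X_r))$ to $a'X_r$. Let $m\geq1$ be its order of vanishing at $0$, and let $\ell$ be the line spanned by its leading coefficient. Take now $\varphi=\varphi_{K,\ell}$ with $K=\C^n\setminus aX_r$. The subharmonic function $\varphi\circ f$ equals $|f|^2$ outside a compact subset of $\Sigma$, so its total mass is $\int_\Sigma f^*\omega_0/\pi\leq A$. As $w\to0$ we have $\mu_1(f)=O(|w|^{2m})$ and $\mu_2(f)=O(|w|^{2m+2})$. By (\ref{growth}), the mass of $dd^c(\varphi\circ f)$ at $0$ is therefore at least
\[
\inf_{v\in K}\big(m\mu_1(v)+(m+1)\mu_2(v)\big)\geq ma .
\]
Since $2a>\frac32$, this forces $m=1$. Then $\ell=x$, and the infimum is $a\,r_-(x)$.
\end{proof}

Let $M_J$ be the space of $J$-lines modulo the reparametrizations $w\mapsto\lambda w$, $\lambda\in\C^*$. We use the following standard facts from \cite{Gr} and \cite[Chapters 3--7]{MS}. For generic $J\in\mathcal J_a$ the space $M_J$ is a closed oriented manifold of dimension $2n-2$. A generic path in $\mathcal J_a$ gives a compact oriented cobordism between the spaces at its ends. The map $y\co M_J\to P$ has degree one, this being the count of lines through two points of $\CP^n$. Compactness holds because the class of a line is indecomposable and $\phi(0)\notin P$. Transversality can be achieved within $\mathcal J_a$ because every $J$-line is simple and crosses the shells $\phi(a''X_r\setminus\overline{a'X_r})$ with $a<a'<a''<1$, where $J$ may be perturbed freely.

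Both $\tilde x$ and $\tilde y$ are $\C^*$-equivariant maps to $\C^n\setminus\{0\}$. So $x$ and $y$ pull back the tautological bundle to isomorphic bundles on $M_J$. If $\mathsf h$ is the positive generator of $H^2(P;\Z)$, it follows that
\begin{equation}\label{chern}
x^*\mathsf h=y^*\mathsf h .
\end{equation}
In particular $x$ has degree one as well.

\subsection{Paths between two peaks}\label{peaks}
We fix the following objects for the rest of the paper. Let $\ell_0\in P$ be a point and $\Pi$ the hyperplane orthogonal to it. Let $Z_0$ be a small closed ball around $\ell_0$, let $Z_1$ be a small closed tubular neighborhood of $\Pi$, and put $Z=Z_0\sqcup Z_1$. The complement $P\setminus Z\approx S^{2n-3}\times(0,1)$ is simply connected. Let $\hat\gamma$ be a shortest geodesic from $\ell_0$ to a point $\ell_1\in\Pi$, and let $\gamma=\hat\gamma\setminus Z^\circ$. Let $\Lambda\subset\Pi$ be a projective line through $\ell_1$. Homology is always taken with integer coefficients.

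Given $r$ and $r'$, a compact set $A\subset P$ and an open set $O\subset P$, write $A\succ O$ if
\[
\min_A r_->\sup_{P\setminus O}r'_+ .
\]

\begin{prop}\label{paths}
Let $1\leq r,r'\leq\frac32$, and let $O_0\supset O_1\supset\cdots$ be open sets containing $Z$. Assume that
\[
\{\ell_0\}\succ Z_0^\circ,\qquad \Lambda\succ Z^\circ,\qquad \hat\gamma\succ O_k\ \text{ for all }k.
\]
If $X_r\hookrightarrow X_{r'}$, then there are classes $g_k\in H_1(O_k,Z)$ with $\partial g_k=[Z_1]-[Z_0]\in H_0(Z)$ such that inclusion sends $g_{k+1}$ to $g_k$.
\end{prop}

\begin{proof}
Choose an increasing sequence $a_k\in(\frac34,1)$ such that the three assumed inequalities involving $Z_0^\circ$, $Z^\circ$ and $O_k$ still hold when their left sides are multiplied by $a_k$. They then also hold on neighborhoods of $\ell_0$, $\Lambda$ and $\hat\gamma$ respectively. By (\ref{ineq}), for any $J\in\mathcal J_{a_k}$ and any $J$-line,
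\begin{itemize}
\item if $x$ is near $\ell_0$ then $y\in Z_0$;
\item if $x$ is near $\Lambda$ then $y\in Z$;
\item if $x$ is near $\hat\gamma$ then $y\in O_k$.
\end{itemize}
Take a generic $J\in\mathcal J_{a_k}$, and perturb $\hat\gamma$ slightly so that it and its endpoints are transverse to $x\co M_J\to P$. Then $x^{-1}(\hat\gamma)$ is a compact oriented one-manifold, and its image under $y$ defines $g_k\in H_1(O_k,Z)$. Applying the same construction to a generic path in $\mathcal J_{a_k}$ and a small homotopy of arcs shows that $g_k$ is independent of the choices. Since $\mathcal J_{a_{k+1}}\subset\mathcal J_{a_k}$, it follows that $g_{k+1}$ maps to $g_k$.

It remains to find $\partial g_k$. The preimage of the initial point of $\hat\gamma$ has signed count $\deg x=1$, and $y$ maps it into $Z_0$. For the final point, we may arrange that it lies on a projective line $\Lambda'$ near $\Lambda$ that is transverse to $x$. The closed oriented surface $x^{-1}(\Lambda')$ splits as $S_0\sqcup S_1$ with $y(S_i)\subset Z_i$. As $Z_0$ is contractible, (\ref{chern}) gives
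\[
\deg(x\co S_0\to\Lambda')=\langle x^*\mathsf h,[S_0]\rangle=\langle y^*\mathsf h,[S_0]\rangle=0 .
\]
So the preimage of the final point has signed count $0$ in $S_0$, and hence $1$ in $S_1$.
\end{proof}

\section{Towers}\label{towers}

This section is purely algebraic. The equations that we will be able to realize geometrically are those in which each unknown has a single parent.

\begin{dfn}
A \textbf{tower} consists of finite nonempty linearly ordered sets $I_k$ ($k\geq0$), nondecreasing maps $\pi\co I_{k+1}\to I_k$, a positive integer $m_j$ for each $j\in I_{k+1}$, and integers $\xi_k$. We require that $I_0$ have one element. Write $e_k=\min I_k$, and define affine maps $F_k\co\Z^{I_{k+1}}\to\Z^{I_k}$ by
\[
F_k(b)_i=\sum_{\pi(j)=i}m_jb_j+\begin{cases}\xi_k&\text{if }i=e_k,\\0&\text{otherwise.}\end{cases}
\]
A \textbf{solution} of the tower is a sequence $b^k\in\Z^{I_k}$ with $F_k(b^{k+1})=b^k$ for all $k$.
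\end{dfn}

\begin{prop}\label{encode}
One can assign a tower to each $T\in\Tr$ so that the tower has a solution if and only if $T$ is ill-founded. The $\xi_k$ do not depend on $T$, and for each $k$ the sets $I_0,\ldots,I_k$, with their orders, maps and multiplicities, depend only on whether each of finitely many given sequences belongs to $T$.
\end{prop}

\begin{proof}
For a finite sequence $\sigma$, write $|\sigma|$ for its length and $\sigma j$ for the result of appending $j$. Put $w(\sigma)=|\sigma|+\sum_i\sigma_i$. Let $q_\sigma$ be $2$ if $|\sigma|$ is even and $3$ if it is odd. Let $T^*$ be the tree of those $\sigma$ that termwise dominate some element of $T$ of the same length. If $T^*$ has a branch, then the elements of $T$ dominated by its initial segments form an infinite, finitely branching tree. By K\"onig's lemma $T$ is then ill-founded.

Let $I_k$ be the finite set of pairs $(\sigma,j)\in T^*\times\N$ with $w(\sigma)+j=k$. The preimage of $(\sigma,j)$ under $\pi$ consists of $(\sigma,j+1)$, with multiplicity $q_\sigma$, followed by $(\sigma j,0)$, with multiplicity $1$; the latter is omitted if $\sigma j\notin T^*$. This determines the orders inductively, and $e_k=(\varnothing,k)$. Let $\xi_k$ be $1$ for even $k$ and $0$ for odd $k$. The first $k+1$ levels depend only on the elements of $T$ with $w\leq k$.

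Write $b_\sigma=b_{\sigma,0}$, and put $b_\sigma=0$ for $\sigma\notin T^*$. The equations of the tower are
\begin{equation}\label{system}
b_{\sigma,j}=q_\sigma b_{\sigma,j+1}+b_{\sigma j}+\begin{cases}\xi_j&\text{if }\sigma=\varnothing,\\0&\text{otherwise,}\end{cases}\qquad(\sigma\in T^*,\ j\in\N).
\end{equation}

Suppose that there is a solution. Iterating (\ref{system}) gives the identities of $q_\sigma$-adic integers
\[
b_\varnothing=-\frac13+\sum_j2^jb_{\varnothing j},\qquad
b_\sigma=\sum_jq_\sigma^jb_{\sigma j}\quad(\sigma\neq\varnothing).
\]
The first shows that some $b_{\varnothing j}$ is nonzero. The second shows that if $b_\sigma\neq0$ then some $b_{\sigma j}$ is nonzero. So $T^*$ has a branch, and $T$ is ill-founded.

Conversely let $(f_0,f_1,\ldots)$ be a branch of $T$. Call $\sigma$ \emph{good} if it termwise dominates $(f_0,\ldots,f_{|\sigma|-1})$. Good sequences belong to $T^*$, and $\sigma j$ is good exactly when $\sigma$ is good and $j\geq f_{|\sigma|}$. Set $b_{\sigma,j}=0$ whenever $\sigma$ is not good. We choose the other unknowns by induction on $|\sigma|$, starting with $b_\varnothing=\sum_{j<f_0}2^j\xi_j$, and arranging that $q_\sigma^{f_{|\sigma|}}$ divides $b_\sigma$ for every good $\sigma\neq\varnothing$.

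Suppose that $\sigma$ is good and $b_\sigma$ has been chosen. For $j<f_{|\sigma|}$ we have $b_{\sigma j}=0$, and our condition on $b_\sigma$ ensures that (\ref{system}) successively defines integers $b_{\sigma,j+1}$. For each $j\geq f_{|\sigma|}$ in turn, (\ref{system}) defines an integer $b_{\sigma,j+1}$ provided that $b_{\sigma j}$ has a certain residue modulo $q_\sigma$. Since $q_{\sigma j}$ is prime to $q_\sigma$, we can choose $b_{\sigma j}$ to have this residue and to be divisible by the required power of $q_{\sigma j}$.
\end{proof}

\section{Twists}\label{twists}

We now realize a tower by a nested sequence of subsets of $P$ with many symmetries. Recall $Z$ and $\gamma$ from Section \ref{peaks}.

A \emph{tube} $Q$ is a symplectically embedded copy in $P\setminus Z$ of
\[
[-\eta,\eta]\times\R/2\pi\Z\times\{z\in\C^{n-2}\mid|z|\leq R\},
\]
with coordinates $(p,\theta,z)$ and form $dp\wedge d\theta+\omega_0$. We require that it meet $\gamma$ exactly in the axis $\{\theta=0,\,z=0\}$, with $p$ increasing from $Z_0$ toward $Z_1$. Its \emph{core} is the oriented circle $\{p=0,\,z=0\}$. A set is \emph{thin} for $Q$ if it meets $Q$ only where $|z|<R/2$.

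A \emph{profile} is a smooth function $\kappa$ on $[-\eta,\eta]$ that equals $0$ near $-\eta$, equals $2\pi$ near $\eta$, and has $\int p\,\kappa'(p)\,dp=0$. It need not be monotone, so there are profiles whose derivative is supported in any prescribed subinterval. The \emph{twist} $\tau_\kappa\co P\to P$ is the bijection given by $(p,\theta,z)\mapsto(p,\theta+\kappa(p),z)$ on $Q$ and by the identity elsewhere. It restricts to a symplectic embedding of any thin open set.

\begin{lemma}\label{profile}
For any two profiles $\kappa_0,\kappa_1$ there is a Hamiltonian isotopy $\vartheta_t$ supported in $Q$ such that $\vartheta_1\tau_{\kappa_0}=\tau_{\kappa_1}$ on thin sets. It preserves every function whose restriction to $Q$ depends only on $z$ and is supported where $|z|<R/2$.
\end{lemma}

\begin{proof}
Integration by parts gives $\int(\kappa_1-\kappa_0)=0$, so $\kappa_1-\kappa_0=K'$ with $K$ supported in $(-\eta,\eta)$. Use the flow of $\pm K(p)\beta(|z|)$, where $\beta$ equals $1$ on $[0,R/2]$ and vanishes near $R$.
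\end{proof}

\begin{prop}\label{realize}
Given a tower, one can choose for each $k\geq0$ disjoint tubes $Q_i$ ($i\in I_k$) with cores $c_i$, an open set $N_k$, a smooth function $\chi_k\co P\to[0,1]$, and maps $\psi_i\in\Ham(P)$ ($i\in I_k$) with the properties below. Here
\[
\Gamma_k=Z\cup\gamma\cup\bigcup_{i\in I_k}c_i,\qquad Y_k=\{\chi_k=1\}^\circ,\qquad Y_{-1}=P,
\]
and $G_k\subset\Ham(P)$ is the subgroup that fixes $Z$ pointwise and preserves $\chi_0,\ldots,\chi_k$.
\begin{itemize}
\item[(i)] $\Gamma_k\subset Y_k\subset\supp\chi_k\subset N_k\subset Y_{k-1}$, and $N_k$ deformation retracts onto $\Gamma_k$. Also $Q_i\subset Y_{k-1}$ for $i\in I_k$.
\item[(ii)] On $Q_i$, $i\in I_k$, the function $\chi_k$ depends only on $z$, equals $1$ near $z=0$, and is supported where $|z|<R/2$.
\item[(iii)] For $i\in I_k$ the map $\psi_i$ lies in $G_k$ and agrees on $\supp\chi_k$ with a twist of $Q_i$.
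\item[(iv)] For $j\in I_{k+1}$ the core $c_j$ is homologous in $Y_k$ to $m_jc_{\pi(j)}$, and $\psi_j$ is joined to $\psi_{\pi(j)}^{m_j}$ by a smooth path in $G_k$.
\end{itemize}
The choices at level $k$ depend only on the levels $I_0,\ldots,I_k$ of the tower.
\end{prop}

\begin{proof}
We construct level $k+1$ from level $k$, and treat level $0$ as the case $k=-1$. Note that a Hamiltonian supported in $Y_k$ and locally constant near $Z$ generates a path in $G_k$.

\emph{Step 1: the new tubes.} Suppose that $k\geq0$, and fix $i\in I_k$. Assign disjoint open intervals $J_j\subset(-\eta,\eta)$ to the elements $j\in\pi^{-1}(i)$. By (ii), for small $R'$ the sets
\[
B_j=J_j\times\R/2\pi\Z\times\{|z|<R'\}\subset Q_i
\]
lie in $Y_k$. Pick $p_j\in J_j$ and put $\zeta(\theta)=(\ep(e^{\sqrt{-1}\theta}-1),0,\ldots,0)$ for a small $\ep>0$. The map
\[
(p,\theta,z)\mapsto\Big(p_j+\frac{p-\omega_0(z,\zeta'(\theta))}{m_j},\ m_j\theta,\ z+\zeta(\theta)\Big)
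\]
is symplectic. For small $|p|$ and $|z|$ it is injective and meets $\gamma$ only along the axis. So it defines a tube $Q_j\subset B_j$ whose core winds $m_j$ times around $B_j$.

By Lemma \ref{profile} and (i)--(iii), we can join $\psi_i$ within $G_k$ to a map $\psi$ that agrees on $\supp\chi_k$ with a twist of $Q_i$ of any profile we like. Choose the profile to have derivative supported in a closed subinterval of $J_j$ lying to the right of $Q_j$. Put $f_j=\psi^{m_j}$.

If $k=-1$, let $j$ be the element of $I_0$. Put $B_j=P\setminus Z$, let $f_j$ be the identity, and let $Q_j$ be any tube. (One exists by the neighborhood theorem for isotropic curves.)

\emph{Step 2: matching along an arc.} Write $\Gamma=\Gamma_{k+1}$, and fix $j\in I_{k+1}$. Let $\tau$ be a twist of $Q_j$ whose profile has derivative supported in $\{p>0\}$. There is a compact arc $\alpha\subset\gamma\cap B_j$, disjoint from $c_j$, such that $f_j$ and $\tau$ are both the identity near the set $\Gamma'$ obtained by deleting the interior of $\alpha$ from $\Gamma$. The two ends of $\alpha$ lie in different components of $\Gamma'$.

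The arcs $f_j|_\alpha$ and $\tau|_\alpha$ are homotopic in $B_j$ relative to their ends. For $k\geq0$ this is because each is obtained from $\alpha$ by inserting a loop of class $m_j$ in $\pi_1(B_j)=\Z$, and for $k=-1$ it is because $B_j$ is simply connected. Now $\dim P\geq4$ and $\Gamma\cap B_j$ is one-dimensional. By general position, the two arcs are therefore joined by an isotopy $\alpha_t$ in $B_j$ that is fixed near the ends and otherwise avoids $\Gamma'$.

Since $\alpha_t$ is an arc, there is a function $H_t$ near it whose Hamiltonian vector field along it is $\partial_t\alpha_t$, and which is constant near each end. We extend $H_t$ by these two constants to neighborhoods of the two components of $\Gamma'$, and cut it off inside $Y_k$. The time-one map $\sigma$ of $H_t$ has the property that the germ $g=\tau^{-1}\sigma f_j$ along $\Gamma$ fixes $\alpha$ pointwise and is the identity near $\Gamma'$.

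\emph{Step 3: matching near the arc.} The derivative of $g$ along $\alpha$ is a loop of symplectic matrices, and so has a Maslov index. For $l\in\Z$, change the coordinates on $Q_j$ by the symplectic map
\[
(p,\theta,z)\mapsto\big(p-\tfrac l2|z_1|^2,\ \theta,\ e^{\sqrt{-1}\,l\theta}z_1,\ z_2,\ldots,z_{n-2}\big),
\]
shrinking the tube as necessary. This leaves $c_j$ and $\tau|_\alpha$ unchanged, and it changes the Maslov index by $\pm l$. So we may assume that the index is zero.

Choose Darboux coordinates $(q,q^*,v)\in\R\times\R\times\C^{n-2}$ near $\alpha$ in which $\alpha$ lies on the $q$-axis. Along $\alpha$ the derivative of $g$ fixes $\partial_q$, and hence preserves $dq^*$. Therefore the conjugates of $g$ by the conformally symplectic maps $(q,q^*,v)\mapsto(q,t^2q^*,tv)$ extend smoothly to $t=0$. The limit has the form
\[
(q,q^*,v)\mapsto\big(q,\ q^*+S_q(v),\ A(q)v\big),
\]
where $A$ is a loop in $Sp(2n-4)$ of Maslov index zero. Here $S_q$ is the unique quadratic form that makes the map symplectic. Contracting $A$, we obtain an isotopy $g_t$ from $g$ to the identity through symplectic germs that fix $\alpha$ and are the identity near its ends.

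As in Step 2, the isotopy $\tau g_t$ is induced by a Hamiltonian that is supported in $Y_k$ and locally constant near $\Gamma'$. Altogether we have joined $f_j$, within $G_k$, to a map $f_j'$ that equals $\tau$ on a neighborhood of $\Gamma$.

\emph{Step 4: the new function.} Let $N_{k+1}\subset Y_k$ be an open regular neighborhood of $\Gamma$. Take it small enough that, for every $j\in I_{k+1}$, it is thin for $Q_j$ and $f'_j$ agrees on it with the twist of $Q_j$ chosen above. Let $\chi\co P\to[0,1]$ be smooth, supported in $N_{k+1}$, and equal to $1$ near $\Gamma$. Choose $\ep>0$ so that the region $\{|p|\leq2\ep,\,|z|\leq\ep\}$ of each $Q_j$ lies in $N_{k+1}$. Take bump functions $\lambda(p)$ and $\beta(z)$, where $\lambda$ is supported in $(-2\ep,2\ep)$ and equals $1$ on $[-\ep,\ep]$, while $\beta$ is supported in $\{|z|<\ep\}$ and equals $1$ near $0$. Define
\[
\chi_{k+1}=\lambda\beta+(1-\lambda)\chi\ \text{ on each }Q_j,\qquad\chi_{k+1}=\chi\ \text{ elsewhere.}
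\]

By Lemma \ref{profile} we can join $f_j'$, within $G_k$, to a map $\psi_j$ that agrees on $N_{k+1}$ with a twist of $Q_j$ whose profile has derivative supported in $(-\ep,\ep)$. That twist preserves $\chi_{k+1}$, so $\psi_j\in G_{k+1}$. Finally, shorten each $Q_j$ to its part with $|p|\leq\ep$. Then (i)--(iv) hold.
\end{proof}

\section{Ridges}\label{ridges}

For each tree $T$, apply Proposition \ref{realize} to the tower given by Proposition \ref{encode}. We usually suppress $T$ from the notation. For each $k$, the objects at level $k$ are locally constant functions of $T$ that take only finitely many values. Put
\[
\Psi_k=\psi_{e_0}^{\xi_0}\cdots\psi_{e_{k-1}}^{\xi_{k-1}},\qquad
\chi_k'=\chi_k\circ\Psi_k^{-1},\qquad O_k=\Psi_k(N_k),
\]
with $\Psi_0$ the identity. Since $\psi_{e_l}\in G_l$, we have $\chi'_k=\chi_k\circ\Psi_l^{-1}$ for all $l\geq k$. Moreover
\[
Z\subset O_{k+1}\subset\Psi_k(Y_k)\subset\supp\chi_k'\subset O_k .
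\]

Choose smooth functions $\chi_k^W\co P\to[0,1]$, independent of $T$, that equal $1$ near $Z\cup\gamma$ and are supported in the open set $\bigcap_TY_k$. Choose also a smooth function $\chi_*\co P\to[0,2]$ supported in $Z^\circ$ that equals $2$ near $\ell_0$, equals $1$ near $\Pi$, and is at most $1$ on $Z_1$. For positive constants $\delta_*,\delta_0,\delta_1,\ldots$ define
\begin{gather*}
r_T=1+\delta_*\chi_*+\sum_k\delta_k\chi_k,\qquad
r'_T=1+\delta_*\chi_*+\sum_k\delta_k\chi'_k,\\
r^W=1+\delta_*\chi_*+\sum_k\delta_k\chi^W_k .
\end{gather*}
The domains of Theorem \ref{family} are
\[
U_T=X_{r_T},\qquad V_T=X_{r'_T},\qquad W=X_{r^W}.
\]

We now specify the constants, independently of $T$. Let $\rho_k>0$ be a lower bound, valid for all $T$, for the distance $d$ from $\hat\gamma$ to $\{\chi_k^W\neq1\}$ and for that from $\supp\chi_k'$ to $P\setminus O_k$. Let $\rho_*>0$ be a lower bound for the distances from $\ell_0$ to $\{\chi_*\neq2\}$, from $\Lambda$ to $\{\chi_*\neq1\}$, and from $Z_i\cap\supp\chi_*$ to $P\setminus Z_i^\circ$ for $i=0,1$. We take the constants so small that
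\begin{equation}\label{small}
\sum_{l\geq k}\delta_l\leq\rho_k^2\quad\text{for all }k,\qquad 2\delta_*+\sum_l\delta_l\leq\rho_*^2 .
\end{equation}
We also require, for all $T$ and all $l\leq k$, that
\begin{equation}\label{smooth}
\delta_k\|\chi_k\circ\Psi_l^{-1}\|_{C^k}\leq2^{-k},\qquad\delta_k\|\chi_k^W\|_{C^k}\leq2^{-k}.
\end{equation}
Then the series converge in $C^\infty$, uniformly in $T$, so $r_T$ and $r'_T$ depend continuously on $T$. After decreasing the constants further, all of these functions take values in $[1,\frac98]$ and all of the domains lie in $\mathcal U$.

Write $s_k=1+\delta_0+\cdots+\delta_k$, with $s_{-1}=1$ and $s_\infty=\lim s_k$. Put $\ep_k=s_\infty-s_k$. Any $\Theta\in\Psi_kG_k$ fixes $Z$ pointwise and has $\chi_l'\circ\Theta=\chi_l$ for $l\leq k$. Therefore
\begin{equation}\label{close}
|r_T'\circ\Theta-r_T|\leq\ep_k\qquad\text{for all }\Theta\in\Psi_kG_k .
\end{equation}

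\begin{lemma}\label{connect}
For $b\in\Z^{I_k}$ let $\Theta_b=\Psi_k\prod_{i\in I_k}\psi_i^{b_i}$, with the factors written in increasing order of $i$. If $b=F_k(b')$, then $\Theta_b$ and $\Theta_{b'}$ are joined by a smooth path in $\Psi_kG_k$.
\end{lemma}

\begin{proof}
We have $\Psi_k^{-1}\Theta_{b'}=\psi_{e_k}^{\xi_k}\prod_{j\in I_{k+1}}\psi_j^{b_j'}$. By Proposition \ref{realize}(iv) this is joined within $G_k$ to
\[
\psi_{e_k}^{\xi_k}\prod_{j\in I_{k+1}}\psi_{\pi(j)}^{m_jb_j'}.
\]
Because $\pi$ is nondecreasing and $e_k$ is the least element of $I_k$, the last product equals $\prod_i\psi_i^{b_i}$ without any reordering.
\end{proof}

\begin{lemma}\label{levels}
For every $T$, the functions $r=r^W$ and $r'=r'_T$ and the sets $O_k$ satisfy the hypotheses of Proposition \ref{paths}.
\end{lemma}

\begin{proof}
It suffices to prove the following two rows of bounds:
\[
\begin{array}{lll}
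r_-\geq s_\infty\text{ on }\hat\gamma,& r_-\geq s_\infty+\delta_*\text{ on }\Lambda,& r_-(\ell_0)\geq s_\infty+2\delta_*,\\[3pt]
r'_+\leq s_{k-1}\text{ off }O_k,& r'_+\leq s_\infty\text{ off }Z^\circ,& r'_+\leq s_\infty+\delta_*\text{ off }Z_0^\circ .
\end{array}
\]
We use (\ref{small}) throughout. Abbreviate $d=d(\ell,\ell')$. Since $r,r'\geq1$, we have $(1+d^2)r\geq r+d^2$ and $(1-d^2)r'\leq r'-d^2$.

Let $\ell\in\hat\gamma$, and suppose that $r(\ell')<s_\infty$. If $k$ is least with $\chi_k^W(\ell')\neq1$, then $r(\ell')+d^2\geq s_{k-1}+\rho_k^2\geq s_\infty$. This proves the first bound. If $\ell\in\Lambda$ or $\ell=\ell_0$, then either $\chi_*(\ell')=\chi_*(\ell)$, in which case $\ell'\in Z$ and $r(\ell')=s_\infty+\delta_*\chi_*(\ell)$, or else $r(\ell')+d^2\geq1+\rho_*^2\geq s_\infty+2\delta_*$. This completes the first row.

For the second row, note that if $\ell\notin Z_i^\circ$ and $\ell'\in Z_i\cap\supp\chi_*$, then $r'(\ell')-d^2\leq s_\infty+2\delta_*-\rho_*^2\leq1$. Since $r'\leq s_\infty$ off $\supp\chi_*$ and $r'\leq s_\infty+\delta_*$ on $Z_1$, the last two bounds follow. For the remaining one, let $\ell\notin O_k$; we need only consider $\ell'\notin\supp\chi_*$. If $\ell'\in\supp\chi_k'$ then $r'(\ell')-d^2\leq s_\infty-\rho_k^2\leq s_{k-1}$. Otherwise $\chi_l'(\ell')=0$ for all $l\geq k$, so $r'(\ell')\leq s_{k-1}$.
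\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
(a) Since $\chi_k^W\leq\chi_k$ we have $W\subset U_T$. By (\ref{smooth}), the difference
\[
r'_T-r_T\circ\Psi_l^{-1}=\sum_{k>l}\delta_k\big(\chi_k\circ\Psi_k^{-1}-\chi_k\circ\Psi_l^{-1}\big)
\]
tends to zero in $C^\infty$ as $l\to\infty$. So $\hat\Psi_l(U_T)\to V_T$ by (\ref{lift}), and $d_f(U_T,V_T)=1$ by (\ref{close}) and Proposition \ref{flex}(i).

(b) If $T$ is ill-founded then its tower has a solution $(b^k)$. Concatenating the paths from Lemma \ref{connect} gives a smooth path $\Theta_t$, $t\geq0$, that lies in $\Psi_kG_k$ for $t\in[k,k+1]$. By (\ref{close}) and Proposition \ref{flex}(ii), $U_T\cong V_T$.

(c) Suppose that $W\hookrightarrow V_T$. By Lemma \ref{levels} and Proposition \ref{paths}, there are compatible classes $g_k\in H_1(O_k,Z)$ with boundary $[Z_1]-[Z_0]$. The group $H_1(N_k,Z)$ is freely generated by $\gamma$ and the $c_i$, $i\in I_k$. So there are unique $b^k\in\Z^{I_k}$ with
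\[
g_k=(\Psi_k)_*\Big(\gamma+\sum_{i\in I_k}b^k_ic_i\Big).
\]
In $H_1(Y_k,Z)$ we have $c_j=m_jc_{\pi(j)}$ for $j\in I_{k+1}$. The map $\psi_{e_k}$ acts on $Y_k$ as a twist, so it fixes the classes $c_i$, $i\in I_k$, and sends $\gamma$ to $\gamma+c_{e_k}$. Since $\Psi_{k+1}=\Psi_k\psi_{e_k}^{\xi_k}$, the image of $g_{k+1}$ in $H_1(O_k,Z)$ is therefore
\[
(\Psi_k)_*\Big(\gamma+\xi_kc_{e_k}+\sum_{j\in I_{k+1}}m_jb_j^{k+1}c_{\pi(j)}\Big).
\]
This must equal $g_k$, which says that $F_k(b^{k+1})=b^k$. So the tower has a solution, and $T$ is ill-founded by Proposition \ref{encode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{criteria}]
A radial stretch that is linear near the origin gives a diffeomorphism from the open unit ball $B$ to each $U\in\mathcal C_{2n}$, depending continuously on $U$. Let $\omega_U$ be the pullback of $\omega_0$. The triples $(U,V,f)$ with $f\in C^\infty(B,B)$ and $f^*\omega_V=\omega_U$ form a closed subset of a Polish space. Within this subset, injectivity and surjectivity of $f$ are each countable intersections of open conditions. So the three sets in Theorem \ref{main} are analytic.

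By Theorem \ref{family}, each of the statements $U_T\cong V_T$, $U_T\hookrightarrow V_T$ and $W\hookrightarrow V_T$ holds exactly when $T$ is ill-founded. Since $U_T$ and $V_T$ depend continuously on $T$, the three sets are complete analytic.

For Corollary \ref{criteria}, the set of $T$ with $(U_T,V_T)\in\mathcal R$ is Borel and contains all ill-founded trees. The ill-founded trees do not form a Borel set, so it contains some other tree $T$. The pair $(U_T,V_T)$ is as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ordinals}]
Put $a_k=1-2\ep_k$. By (\ref{lift}), (\ref{close}) and the inequality $r^W\leq r_T$, any lift of an element of $\Psi_kG_k$ maps $\overline{a_kW}$ into $V_T$. Choose lifts $\hat\Theta_b$ for $b\in\Z^{I_k}$ by induction on $k$, obtaining $\hat\Theta_{b'}$ from $\hat\Theta_{F_k(b')}$ by lifting the path from Lemma \ref{connect}. This defines maps $\Z^{I_k}\to E_k^0(V_T)$ that intertwine $F_k$ with restriction.

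Define $D_k^0(T)=\Z^{I_k}$ and $D_k^{\alpha+1}(T)=F_k(D_{k+1}^\alpha(T))$, taking intersections at limit ordinals. By induction on $\alpha$, our maps send $D_k^\alpha(T)$ into $E_k^\alpha(V_T)$. Also by induction, for countable $\alpha$ and fixed $b$ the condition $b\in D_k^\alpha(T)$ is Borel in $T$. Thus the set of $T$ with $D_0^\alpha(T)\neq\varnothing$ is Borel. It contains every ill-founded tree, because the terms of a solution are never discarded. Hence it also contains a tree $T$ that is not ill-founded. Then $E_0^\alpha(V_T)\neq\varnothing$, while $W$ does not embed into $V_T$.
\end{proof}

\end{document}
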